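# Spectral synthesis for finitely generated amenable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Malliavin's theorem on the failure of spectral synthesis does not extend from abelian to amenable discrete groups, not even to finitely generated ones. For the derived subgroup $G$ of the topological full group of any free minimal $\mathbb Z^d$-action on the Cantor set, we determine all closed two-sided ideals of $\ell^1(G)$. The non-zero proper ones form a descending sequence of kernels of permutation representations. We also give a locally finite group whose $\ell^1$-algebra has exactly one non-zero proper closed ideal.

*MSC 2020:* 43A45, 43A20, 46H10, 37B05.

*Keywords:* spectral synthesis, group algebra, closed ideal, amenable group, topological full group.

## 1. Introduction

Spectral synthesis asks whether the ideals of a group algebra can be recovered from representation theory. It is said to hold for a locally compact group $G$ if every closed two-sided ideal of $\mathrm L^1(G)$ is an intersection of kernels of irreducible unitary representations. Compact groups have this property. Schwartz [Sch48] showed that $\mathbb R^3$ does not, and Malliavin [Mal59] proved that it fails for every non-compact abelian group.

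Much less is known outside the abelian case; see [Kan00] for a survey. Feinstein, Kaniuth and Somerset [FKS99] treated finite extensions of abelian groups, for which synthesis again forces compactness. They applied their result to nilpotent groups, to groups with relatively compact commutator subgroup and to Moore groups. They also observed that synthesis holds for Fell's non-compact group with countable dual, which is not discrete. For $\ell^1$-crossed products, de Jeu and Tomiyama [dJT12] proved that synthesis for $\mathrm C(X)\rtimes_{\ell^1}\mathbb Z$ is equivalent to freeness of the action.

These results leave open whether Malliavin's theorem holds for all infinite discrete amenable groups. We answer this question in the negative.

**Theorem A** (See Corollary 6.3). *There are infinite, finitely generated, amenable groups for which spectral synthesis holds.*

No such group is elementary amenable (Remark 6.5). Our examples are the simple groups of Matui [Mat06] and Juschenko–Monod [JM13], and we describe their ideal lattice completely. If $G$ acts on a set $X$, write $\pi_k$ for the permutation representation on $\ell^2(X^k)$ and $P_k$ for its kernel in $\ell^1(G)$. In particular, $P_0$ is the augmentation ideal.

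**Theorem B** (See Theorem 6.2). *Let $G$ be the derived subgroup of the topological full group of a free minimal action of $\mathbb Z^d$ on the Cantor set $X$. The closed two-sided ideals of $\ell^1(G)$ are exactly*
$$\ell^1(G)\supsetneq P_0\supsetneq P_1\supsetneq P_2\supsetneq\cdots\qquad\text{and}\qquad 0 .$$

If finite generation is not required, a much shorter argument gives an example with the smallest possible ideal lattice.

**Theorem C** (See Theorem 6.4). *If $G$ is Hall's universal locally finite group, then the augmentation ideal is the only non-zero proper closed two-sided ideal of $\ell^1(G)$.*

The algebraic counterpart of Theorem C is due to Bonvallet, Hartley, Passman and Smith [BHPS76]. Theorem B has relatives in the work of Formanek and Lawrence on the group ring of the infinite symmetric group [FL76], of Matte Bon on confined subgroups of full groups [MB18], and of Dudko and Medynets on their characters [DM26].

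The specific difficulty in $\ell^1(G)$ is to exclude closed ideals that no unitary representation detects. We compare $P_k$ with the closed ideal $J_k$ generated by the products $(1-g_0)\cdots(1-g_k)$ in which the $g_i$ have disjoint supports. Relations of this kind with two factors were used by Haagerup and Olesen [HO17]. Compressing by idempotents of norm one shows that every non-zero proper closed ideal lies between $J_k$ and $P_k$ for some $k$.

The main step is the equality $J_k=P_k$. To prove it, we reconstruct elements of $J_{k-1}/J_k$ approximately from finitely many matrix coefficients of $\pi_k$, using maps whose norms are bounded independently of the accuracy. Uniformly bounded finite approximations go back to Herz's proof of synthesis for the Cantor set [Her56]. We localise them with slowly varying partitions of unity, a familiar tool in the theory of asymptotic dimension (compare [GWY17]).

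### Structure of the article

Section 2 collects the facts we need about full groups and finite alternating groups. Section 3 introduces the ideals $J_k$, and Section 4 locates an arbitrary closed ideal relative to them. Section 5 constructs the reconstruction maps. Section 6 deduces the three theorems.

## 2. Preliminaries

**Convention 2.1.** From now on groups are discrete, and ideals of $\ell^1(G)$ are closed and two-sided. We identify group elements with their point masses.

### 2.1. Spectral synthesis

The kernel in $\ell^1(G)$ of a unitary representation $\pi$ is an intersection of kernels of irreducible unitary representations, because the C\*-algebra generated by $\pi(G)$ has a separating family of irreducible representations. Spectral synthesis therefore holds as soon as every proper ideal is the kernel of some unitary representation. The zero ideal is the kernel of the regular representation.

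### 2.2. Topological full groups

Fix a free minimal action of $\mathbb Z^d$ on the Cantor set $X$. Let $|\cdot|$ be the maximum norm on $\mathbb Z^d$. Put $\operatorname{dist}(x,tx)=|t|$, and let points in different orbits have infinite distance.

The *topological full group* $F$ consists of the homeomorphisms $g$ of $X$ of the form $gx=t_g(x)x$, where $t_g\colon X\to\mathbb Z^d$ is locally constant. We call $t_g$ the *cocycle* of $g$ and $\max|t_g|$ its *displacement*. By freeness, $\operatorname{supp}g=\{x\mid gx\ne x\}$ is clopen. Unless stated otherwise, we write
$$G=[F,F],\qquad G_U=\{g\in G\mid \operatorname{supp}g\subseteq U\}\quad\text{for clopen }U\subseteq X .$$

The following statement combines known results.

**Theorem 2.2.** *For every non-empty clopen set $U\subseteq X$, the group $G_U$ is simple.*

*Proof.* Let $F_U\le F$ be the group of elements supported in $U$. The transformation groupoid of the action is minimal and almost finite [Mat12, Lemma 6.3], and so is its restriction to $U$ [ABBL23]. The derived subgroup of the full group of such a groupoid is simple [Mat15, Theorem 4.7]. Hence $[F_U,F_U]$ is simple. For $d=1$ this is already [Mat06, Theorem 4.9], applied to the first return map.

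Li's Morita invariance theorem [Li22, Theorem F] applies to minimal ample groupoids with comparison and without isolated units, in particular to ours. It says that $F_U\to F$ induces an isomorphism in homology. Injectivity on abelianisations gives $G_U=G\cap F_U=[F_U,F_U]$. ∎

A *tower* is a pair $(B,E)$ of a non-empty clopen set $B\subseteq X$ and a finite set $E\subseteq\mathbb Z^d$ such that the *levels* $tB$, $t\in E$, are pairwise disjoint. Permuting the levels by translations embeds $\operatorname{Sym}(E)$ in $F$ and $\operatorname{Alt}(E)$ in $G$. By freeness, every finite subset of an orbit has the form $Eb$ for a tower $(B,E)$ with $b\in B$ and $B$ arbitrarily small.

Consequently, for non-empty $U$, minimality shows that $G_U$ contains every finite alternating group. Being simple, it is generated by its elements of order three.

Every $c\in F$ of order three belongs to $G$. Indeed, $\operatorname{supp}c=V\sqcup cV\sqcup c^2V$ for a clopen set $V$, so $c$ lies in a copy of $\operatorname{Sym}(3)$ in $F$. In particular, if $V$ is any $c$-invariant clopen set, then $G$ contains the element $c_V$ that equals $c$ on $V$ and the identity elsewhere.

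### 2.3. Products of finite alternating groups

We use Young's rule and the Littlewood–Richardson rule; see [JK81].

**Lemma 2.3.** *Let $k\ge1$ and $\Omega=\Omega_1\sqcup\dots\sqcup\Omega_n$, where the $\Omega_j$ are finite sets with $|\Omega_j|\ge4(k+1)^2$. Put $H=\prod_j\operatorname{Alt}(\Omega_j)$. The kernel of the action of $\mathbb C[H]$ on $\ell^2(\Omega^k)$ is contained in the ideal generated by the products $(1-\gamma_0)\cdots(1-\gamma_k)$, where $\gamma_0,\dots,\gamma_k\in H$ are disjoint $3$-cycles.*

*Proof.* Since $\mathbb C[H]$ is semisimple, it suffices to show that an irreducible representation annihilating all these products occurs in $\ell^2(\Omega^k)$.

First consider an irreducible representation $\varrho$ of $\operatorname{Alt}(N)$ with $N\ge4(k+1)^2$. It is a constituent of a Specht module $S^\lambda$. After transposing $\lambda$ if necessary, we have $\lambda_1\ge\sqrt N\ge2(k+1)$. Put $l=N-\lambda_1$. By Young's rule, $\varrho$ occurs in the permutation representation on $l$-tuples.

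We claim that for every $r\le\min(l,k+1)$, some product $(1-\gamma_1)\cdots(1-\gamma_r)$ with disjoint $3$-cycles $\gamma_i$ is non-zero in $\varrho$. Choose Young diagrams $\mu^1\subset\dots\subset\mu^r\subseteq(\lambda_2,\lambda_3,\dots)$ with $|\mu^i|=i$, and put $\nu^i=(2i,\mu^i)\subseteq\lambda$. Then $\nu^1=(2,1)$. For $i\ge2$, the skew diagram $\nu^i/\nu^{i-1}$ consists of two adjacent boxes in the first row and one box sharing neither a row nor a column with them. Its skew module therefore contains $S^{(2,1)}$.

It follows that the restriction of $S^\lambda$ to $\operatorname{Sym}(3)^r$ contains $(S^{(2,1)})^{\otimes r}$, on which the product is invertible. If $S^\lambda$ splits over $\operatorname{Alt}(N)$, its two constituents are conjugate under an odd permutation. Conjugation preserves the set of products in question, so the claim holds for both constituents.

Now let $\varrho_1\otimes\dots\otimes\varrho_n$ be an irreducible representation of $H$, with associated numbers $l_1,\dots,l_n$. If $\sum_j l_j\ge k+1$, the claim gives a product of $k+1$ factors that it does not annihilate. Otherwise it occurs in $\ell^2(\prod_j\Omega_j^{l_j})$, and hence in $\ell^2(\Omega^k)$. ∎

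## 3. Ideals generated by differences: basic results

For $f\in\ell^1(G)$ and $a,b\in X^k$, the corresponding matrix coefficient of $\pi_k(f)$ is
$$\hat f(b,a)=\sum_{g:\ ga=b}f(g).$$
Summing over the last coordinate of $b$ shows that $P_k\subseteq P_{k-1}$.

**Definition 3.1.** For $k\ge0$, let $J_k$ be the ideal of $\ell^1(G)$ generated by all products $(1-g_0)\cdots(1-g_k)$ in which $g_0,\dots,g_k\in G$ have pairwise disjoint supports. Put $J_{-1}=\ell^1(G)$.

Clearly $J_0=P_0$. Write $\omega(U)$ for the linear span of $\{1-g\mid g\in G_U\}$. The algebras $\omega(U)$ and $\omega(V)$ commute when $U$ and $V$ are disjoint. For an operator $A$ on $\ell^2(X^k)$, let $\mathcal S(A)$ be the sum of its conjugates under the $k!$ permutations of the coordinates.

**Lemma 3.2.** *Let $U_1,\dots,U_r$ be disjoint clopen sets, $y_i\in\omega(U_i)$ and $h\in G$. If $r>k$, then $\pi_k(hy_1\cdots y_r)=0$. If $r=k$, then*
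$$\pi_k(hy_1\cdots y_k)=\mathcal S\big(\pi_1(hy_1)\otimes\dots\otimes\pi_1(hy_k)\big).$$
*In particular, $J_k\subseteq P_k$ and $J_{k-1}\not\subseteq P_k$.*

*Proof.* Apply the operators to $\delta_a$ with $a\in X^k$. If some $U_i$ contains no coordinate of $a$, all expressions vanish. This is always the case when $r>k$. In the remaining case $r=k$ and each $U_i$ contains exactly one coordinate of $a$. Then $y_i$ acts on that coordinate alone, which gives the formula. ∎

The next two rules govern all our calculations modulo $J_k$.

**Lemma 3.3.** *Let $k\ge1$, let $U_1,\dots,U_k$ be disjoint clopen sets, and let $y_i\in\omega(U_i)$.*

1. *If $h,h'\in G$ agree on $\bigcup_iU_i$, then $hy_1\cdots y_k\equiv h'y_1\cdots y_k\pmod{J_k}$.*
2. *If $V_1,\dots,V_n\subseteq U_1$ are disjoint clopen sets and $z_j\in\omega(V_j)$, then*
$$\Big(1-\prod_j(1-z_j)\Big)y_2\cdots y_k\equiv\Big(\sum_jz_j\Big)y_2\cdots y_k\pmod{J_k}.$$

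*Proof.* For (1), the support of $h^{-1}h'$ is disjoint from all $U_i$, so $(1-h^{-1}h')y_1\cdots y_k\in J_k$. For (2), expand the product and use that $z_jz_{j'}y_2\cdots y_k\in J_k$ for $j\ne j'$. ∎

We next see that any one non-zero generator of $J_k$ already generates it.

**Proposition 3.4.** *Suppose that an ideal $I$ contains $(1-g_0)\cdots(1-g_k)$, where the $g_i\in G$ are non-trivial and have disjoint supports. Then $J_k\subseteq I$.*

*Proof.* Let $U_0,\dots,U_k$ be disjoint clopen sets with $g_i\in G_{U_i}$. For $y\in\omega(U_1)\cdots\omega(U_k)$, the set
$$\{g\in G_{U_0}\mid(1-g)y\in I\}$$
is a normal subgroup of $G_{U_0}$. By Theorem 2.2, we may therefore replace $g_0$ by an arbitrary element of $G_{U_0}$. Treating the other factors in turn gives $\omega(U_0)\cdots\omega(U_k)\subseteq I$.

Let $V_0,\dots,V_k$ be any disjoint non-empty clopen sets. Choose points $u_i\in U_i$ and $v_i\in V_i$, all in one orbit. An even permutation of the levels of a suitable tower gives $h\in G$ with $hu_i=v_i$ for all $i$. Choose non-trivial $g_i'\in G_{U_i\cap h^{-1}V_i}$. Then $I$ contains $\prod_i(1-g_i')$, and hence $\prod_i(1-hg_i'h^{-1})$. The first paragraph now gives $\omega(V_0)\cdots\omega(V_k)\subseteq I$. ∎

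## 4. Locating ideals by means of idempotents

To extract a finitely supported element from an ideal, we compress by an idempotent that removes prescribed group elements without enlarging the $\ell^1$-norm of the remaining terms.

**Lemma 4.1.** *Let $T\subseteq G$ be finite, let $k\ge1$, and let $a_1,\dots,a_k\in X$ lie in distinct orbits. There is an idempotent $p\in\mathbb C[G]$ with $\|p\|_1=1$ such that:*

1. *$pgp=0$ if $g\in T$ moves some $a_i$;*
2. *$pgp\equiv p\pmod{J_k}$ if $g\in T$ fixes every $a_i$;*
3. *every ideal containing $p$ contains $J_r$ for some $r$;*
4. *every ideal containing $p$ and $J_k$ contains $J_{k-1}$.*

*Proof.* We may assume $1\in T$. Put $Y=\{ga_i\mid g\in T,\ 1\le i\le k\}$. Choose clopen neighbourhoods $U_i$ of $a_i$ so small that the cocycle of every $g\in T$ is constant on each $U_i$, and that the sets $tU_i$, for $ta_i\in Y$, are pairwise disjoint.

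Choose an involution $v_i$ in a copy of $\operatorname{Alt}(4)$ in $G_{U_i}$. For $y=ta_i\in Y$, put $v_y=tv_it^{-1}\in G$. Define
$$q=\prod_{i=1}^k\frac{1-v_i}2,\qquad p=q\prod_{y\in Y\setminus\{a_1,\dots,a_k\}}\frac{1+v_y}2 .$$
The involutions have disjoint supports, so $p$ is an idempotent of norm one.

If $g\in T$ and $y=ga_i\ne a_i$, then $y$ is none of the $a_j$, and $v_yg=gv_i$. Thus
$$pgp=pv_ygp=pgv_ip=-pgp,$$
which proves (1). If $g\in T$ fixes every $a_i$, it is the identity on every $U_i$. Then $gq\equiv q\pmod{J_k}$ by Lemma 3.3, which gives (2). The same lemma gives $p\equiv q\pmod{J_k}$, so (4) follows from Proposition 3.4.

For (3), let $v,v',v''$ be the three involutions of $\operatorname{Alt}(4)$. They are conjugate. The ideal of $\mathbb C[\operatorname{Alt}(4)]$ generated by $1+v$ therefore contains $v-v'$, and hence $1-v''$. Applying this to each factor $1+v_y$, we see that an ideal containing $p$ contains a product $\prod_{y\in Y}(1-w_y)$ with non-trivial, disjointly supported $w_y$. Proposition 3.4 finishes the proof. ∎

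**Proposition 4.2.** *For every non-zero proper ideal $I$ of $\ell^1(G)$, there is $k\ge0$ with $J_k\subseteq I\subseteq P_k$.*

*Proof.* We use the following consequence of the Neumann series in $p\ell^1(G)p$. If $p$ is an idempotent of norm one, then
$$\lambda p+pf'p\in I\ \text{ and }\ \|f'\|_1<|\lambda|\quad\Longrightarrow\quad p\in I. \tag{4.1}$$

After translating and scaling a non-zero element, we find $f\in I$ with $f(1)=1$. Choose a finite set $T\ni1$ such that $f'=f1_{G\setminus T}$ has norm less than one. Non-empty clopen sets are uncountable and orbits are countable. We can therefore choose finitely many points in distinct orbits such that every $g\in T\setminus\{1\}$ moves one of them. The idempotent of Lemma 4.1 satisfies $pfp=p+pf'p$. Hence $p\in I$, and $I$ contains some $J_r$.

Let $k\ge0$ be minimal with $J_k\subseteq I$. If $k=0$, then $I=P_0$, since $J_0=P_0$ has codimension one. Suppose that $k\ge1$ and $I\not\subseteq P_k$. After translating and scaling, there are $f\in I$ and $a\in X^k$ with $\hat f(a,a)=1$. Choose a finite set $T$ such that $f'=f1_{G\setminus T}$ has norm less than $1/2$. Then
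$$\lambda=\sum_{g\in T,\ ga=a}f(g)$$
satisfies $|\lambda|>1/2$. This finite sum is locally constant in $a$, so we may move $a$ slightly and assume that its coordinates lie in distinct orbits.

Lemma 4.1 now gives $pfp\equiv\lambda p+pf'p\pmod{J_k}$. By (4.1) we have $p\in I$, and therefore $J_{k-1}\subseteq I$. This contradicts the choice of $k$. ∎

## 5. Reconstruction from finite subgroups

Throughout this section we fix $k\ge1$ and write $\mathcal Q=\ell^1(G)/J_k$, with the quotient norm. We construct maps into $\mathcal Q$ that depend on only finitely many coefficients of $\pi_k$.

### 5.1. Partitions of unity carried by towers

Our construction needs towers with many unused levels.

**Definition 5.1.** A *padded castle* is a finite family of towers $(B_j,E_j)$, all of whose levels are pairwise disjoint, together with subsets $E_j^\circ\subseteq E_j$ satisfying
$$|E_j^\circ|\ge4(k+1)^2\qquad\text{and}\qquad|E_j|\ge4|E_j^\circ| .$$
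The levels $tB_j$ with $t\in E_j^\circ$ are called *inner*. The castle *$R$-carries* a function $\chi$ on $X$ if every $x$ with $\chi(x)\ne0$ lies in a level $tB_j$ such that $t+s\in E_j^\circ$ for all $|s|\le R$.

These conditions are preserved when the bases $B_j$ are partitioned into smaller clopen sets.

**Lemma 5.2.** *Put $m=(56k^2)^d$. For all $R\in\mathbb N$ and $\delta>0$, there are locally constant functions $\chi_1,\dots,\chi_m\colon X\to[0,1]$ with sum $1$ and the following property. For every $S\subseteq\{1,\dots,m\}$ with $1\le|S|\le k$, the function $\chi_S=\sum_{l\in S}\chi_l$ is $R$-carried by a padded castle and satisfies*
$$|\chi_S(x)-\chi_S(y)|\le\delta\quad\text{whenever }\operatorname{dist}(x,y)\le R .$$

*Proof.* Call a set *$r$-separated* if its distinct points have distance greater than $r$. Every clopen set contains a clopen maximal $r$-separated subset. To see this, partition it into finitely many $r$-separated clopen pieces, using freeness. Then run through the pieces, keeping from each the points at distance greater than $r$ from those already kept.

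Put $\kappa=14k$, and let $N\ge\max(R,4(k+1)^2)$ be a large integer. Let $Y\subseteq X$ be a clopen maximal $N$-separated set. For an integer $r\ge1$, a ball of radius $rN$ is covered by $(2r)^d$ cubes of diameter $N$. It therefore contains at most $(2r)^d$ points of $Y$.

Successively remove from $Y$ clopen maximal $2k\kappa N$-separated subsets $Y_1,Y_2,\dots$. After $m=(4k\kappa)^d$ steps nothing remains, because a remaining point would have $m$ other points of $Y$ within distance $2k\kappa N$. Define
$$\psi_l=\max\big(0,\,2N-\operatorname{dist}(\cdot,Y_l)\big),\qquad\chi_l=\frac{\psi_l}{\psi_1+\dots+\psi_m}.$$
Each $\psi_l$ is locally constant and $1$-Lipschitz along orbits, and the denominator is at least $N$. Hence $|\chi_l(x)-\chi_l(y)|\le(m+1)R/N$ when $\operatorname{dist}(x,y)\le R$. For large $N$ this gives the required estimate.

Fix $S$, and join two points of $\bigcup_{l\in S}Y_l$ when their distance is at most $2\kappa N$. Every component $K$ of this graph has at most $k$ points. Otherwise a connected set of $k+1$ points would contain two points of the same $Y_l$ at distance at most $2k\kappa N$.

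Let $K^+$ and $K^\circ$ be the neighbourhoods of $K$ of radius $\kappa N$ and $3N$, respectively. The sets $K^+$ are pairwise disjoint. Moreover,
$$N\le|K^\circ|\le k(7N)^d,\qquad|K^+|\ge(28kN)^d\ge4|K^\circ| .$$
If $\chi_S(x)\ne0$, the ball of radius $R$ around $x$ lies in some $K^\circ$.

Write each component as $K=Zb$, where $Z\subseteq\mathbb Z^d$ has lexicographically least element $0$. Only finitely many shapes $Z$ occur, and the set $B_Z$ of base points of components of shape $Z$ is clopen. Let $E_Z$ and $E_Z^\circ$ be the neighbourhoods of $Z$ of radius $\kappa N$ and $3N$. The towers $(B_Z,E_Z)$ form the required padded castle. ∎

### 5.2. Lifting matrix coefficients

Fix a padded castle and choose a point $x_j\in B_j$ for each $j$. Put
$$\Omega_j=E_jx_j,\qquad W_j=E_j^\circ x_j,\qquad\Omega=\bigsqcup_j\Omega_j,\qquad W=\bigsqcup_jW_j .$$
Each level contains exactly one point of $\Omega$. We identify $H=\prod_j\operatorname{Alt}(\Omega_j)$ with the corresponding group of level permutations in $G$.

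A *choice of partners* is an injection $\rho\colon W\times\{1,2\}\to\Omega\setminus W$ that maps $W_j\times\{1,2\}$ into $\Omega_j$ for every $j$. For $a\in W$, let $\gamma\in H$ be a $3$-cycle on $\{a,\rho(a,1),\rho(a,2)\}$, and put
$$y_a^\rho=1-\tfrac13(1+\gamma+\gamma^2).$$
For $0\le s\le1$, the element $1-sy_a^\rho$ is a probability measure on $H$.

Call $(b,a)\in W^k\times W^k$ *admissible* if the $a_i$ are distinct, the $b_i$ are distinct, and for each $i$ the points $a_i$ and $b_i$ lie in the same $W_j$. Given such a pair and two choices of partners $\rho,\rho'$, choose $\sigma\in H$ with
$$\sigma a_i=b_i,\qquad\sigma\rho(a_i,e)=\rho'(b_i,e)\qquad(1\le i\le k,\ e=1,2). \tag{5.1}$$
This is possible because $|\Omega_j|\ge3|W_j|+2$, which leaves room to correct the parity. By Lemma 3.3(1), the class of $\sigma y_{a_1}^\rho\cdots y_{a_k}^\rho$ in $\mathcal Q$ does not depend on $\sigma$.

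**Definition 5.3.** For admissible $(b,a)$, put
$$\theta(b,a)=\Big(\frac32\Big)^k\,\mathbb E_{\rho,\rho'}\big[\sigma y_{a_1}^\rho\cdots y_{a_k}^\rho\big]\in\mathcal Q,$$
where $\rho$ and $\rho'$ are independent and uniformly distributed. For operators $M_1,\dots,M_k$ on $\ell^2(X)$, put
$$\Theta[M_1,\dots,M_k]=\sum_{(b,a)\text{ admissible}}\ \prod_{i=1}^kM_i(b_i,a_i)\;\theta(b,a).$$

The element $\theta(b,a)$ is unchanged when the coordinates of $a$ and $b$ are permuted simultaneously. For $g\in G$ and a bounded function $\eta$ on $X$, write $g\eta$ for the operator $\delta_x\mapsto\eta(x)\delta_{gx}$.

The following estimate does not depend on the number of towers or on their size.

**Lemma 5.4.** *Let $g\in G$, and let $\eta_1,\dots,\eta_k$ be bounded real functions on $X$ such that $\eta_i\eta_{i'}=0$ for $i\ne i'$. Then*
$$\|\Theta[g\eta_1,\dots,g\eta_k]\|\le6^k\prod_i\|\eta_i\|_\infty .$$

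*Proof.* By splitting into positive and negative parts, it suffices to prove the bound $3^k$ when $0\le\eta_i\le1$.

Let $W^g=\bigcup_j(W_j\cap g^{-1}W_j)$, and fix $\rho,\rho'$. There is a single $\sigma\in H$ with $\sigma a=ga$ and $\sigma\rho(a,e)=\rho'(ga,e)$ for all $a\in W^g$ and $e=1,2$. It can be used in (5.1) for every non-zero term of the sum. Thus $\Theta[g\eta_1,\dots,g\eta_k]$ is $(3/2)^k$ times the average of the classes of
$$\sigma\prod_{i=1}^k\Big(\sum_{a\in W^g}\eta_i(a)y_a^\rho\Big).$$
By Lemma 3.3(2), applied to each factor, this element is congruent modulo $J_k$ to
$$\sigma\prod_{i=1}^k\Big(1-\prod_{a\in W^g}\big(1-\eta_i(a)y_a^\rho\big)\Big).$$
Each product over $W^g$ is a probability measure, so the last element has norm at most $2^k$. ∎

On differences supported in the inner levels, $\Theta$ recovers the original element exactly.

**Lemma 5.5.** *Let $h\in H$, and let $\gamma_1,\dots,\gamma_k\in H$ be $3$-cycles on disjoint sets $\Delta_i\subseteq W$ such that $h\Delta_i\subseteq W$. Put $M_i=\pi_1(h(1-\gamma_i))$. Then*
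$$\Theta[M_1,\dots,M_k]=h(1-\gamma_1)\cdots(1-\gamma_k)\quad\text{in }\mathcal Q .$$

*Proof.* Both sides are represented by elements of $\mathbb C[H]$. By Lemma 2.3, it suffices to compare their actions on $\ell^2(\Omega^k)$. In this proof we restrict all operators to $\ell^2(\Omega)$ or $\ell^2(\Omega^k)$.

For $a\in W$, put
$$\nu_a^\rho=\tfrac12(\delta_{\rho(a,1)}+\delta_{\rho(a,2)}),\qquad u_a^\rho=\delta_a-\nu_a^\rho,\qquad w_a^\rho=\delta_{\rho(a,1)}-\delta_{\rho(a,2)} .$$
The operator $\pi_1(y_a^\rho)$ is the projection onto the span of the orthogonal vectors $u_a^\rho$ and $w_a^\rho$, whose squared norms are $3/2$ and $2$. For $\sigma$ as in (5.1), we obtain
$$\pi_1(\sigma y_{a_i}^\rho)=\tfrac23\,u_{b_i}^{\rho'}(u_{a_i}^\rho)^*+\tfrac12\,w_{b_i}^{\rho'}(w_{a_i}^\rho)^* .$$
Exchanging the two $\rho'$-partners of $b_i$ changes the sign of $w_{b_i}^{\rho'}$ and leaves all the other vectors unchanged. After taking the tensor product over $i$ and averaging, every term containing a vector $w$ therefore vanishes. Lemma 3.2 gives
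$$\pi_k(\theta(b,a))=\mathcal S\Big(\mathbb E_{\rho,\rho'}\bigotimes_{i=1}^k(\delta_{b_i}-\nu_{b_i}^{\rho'})(\delta_{a_i}-\nu_{a_i}^\rho)^*\Big). \tag{5.2}$$

The matrix $M_i$ is supported on $h\Delta_i\times\Delta_i$, and all pairs $(b,a)$ with $a_i\in\Delta_i$ and $b_i\in h\Delta_i$ are admissible. For these pairs, the joint distribution of the vectors $\nu_{a_i}^\rho$ and $\nu_{b_i}^{\rho'}$, $1\le i\le k$, does not depend on $(b,a)$. It depends only on which tower contains each $\Delta_i$. We may thus replace them in (5.2) by one family of random vectors $\nu_i,\nu_i'$, common to all these pairs.

Every row and every column of $M_i$ has sum zero. Hence
$$\sum_{b_i,a_i}M_i(b_i,a_i)(\delta_{b_i}-\nu_i')(\delta_{a_i}-\nu_i)^*=M_i .$$
Multiplying (5.2) by $\prod_iM_i(b_i,a_i)$ and summing gives $\mathcal S(M_1\otimes\dots\otimes M_k)$. By Lemma 3.2, this is the action of $h\prod_i(1-\gamma_i)$. ∎

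### 5.3. The approximating maps

A *basic element* is a product $z=h(1-c_1)\cdots(1-c_k)$, where $h\in G$ and the $c_i\in G$ have order three and disjoint supports. We regard the factorisation as part of the data.

The basic elements span a dense subspace of $J_{k-1}$. Indeed, their span is invariant under left and right translation. Moreover, $G_U$ is generated by elements $c$ of order three, so $\omega(U)$ is spanned by the products $u(1-c)$ with $u\in G_U$.

We need weighted versions of basic elements. Given $z$ as above and a locally constant function $\eta\colon X\to\mathbb R$, put
$$\eta^{(i)}=\tfrac13(\eta+\eta\circ c_i+\eta\circ c_i^2)\,1_{\operatorname{supp}c_i}.$$
Partition $\operatorname{supp}c_i$ into finitely many $c_i$-invariant clopen sets $V$ on which $\eta^{(i)}$ is constant, and define
$$z_\eta=h\prod_{i=1}^k\Big(\sum_V\eta^{(i)}(V)\,\big(1-(c_i)_V\big)\Big)\in\mathcal Q .$$
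By Lemma 3.3(2), refining the partitions does not change this class, so it is well defined. For the constant function $1$, it is the class of $z$. On any finite-dimensional space of locally constant functions we can use common partitions. There, $\eta\mapsto z_\eta$ is a homogeneous polynomial map of degree $k$.

**Lemma 5.6.** *For every finite set $\mathcal Z$ of basic elements, there is $R\in\mathbb N$ with the following property. Let $\chi\colon X\to[0,1]$ be locally constant and $R$-carried by a padded castle. Assume that $|\chi(x)-\chi(y)|\le\delta$ whenever $\operatorname{dist}(x,y)\le R$. Then there is a linear map $\Psi_\chi\colon\ell^1(G)\to\mathcal Q$ such that*
$$\Psi_\chi(P_k)=0,\qquad\|\Psi_\chi\|\le(6k)^k,\qquad\|\Psi_\chi(z)-z_\chi\|\le k\,12^k\delta\quad(z\in\mathcal Z).$$

*Proof.* Let $R$ bound the displacements of all elements $c_i^e$ and $hc_i^e$, for $e=0,1,2$, that arise from members of $\mathcal Z$. If $\chi=0$, take $\Psi_\chi=0$. Otherwise, partition the bases of the castle so that $\chi$ and the cocycles of these finitely many elements are constant on every level. Apply the construction of Section 5.2 to the resulting castle, and set
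$$\Psi_\chi(f)=\frac1{k!}\sum_{(b,a)\text{ admissible}}\chi(a_1)\cdots\chi(a_k)\,\hat f(b,a)\,\theta(b,a).$$
This map is continuous and vanishes on $P_k$.

*The norm bound.* Partition $W$ randomly into $Z_1,\dots,Z_k$, assigning its points independently and uniformly. For distinct $a_1,\dots,a_k$, the probability that $a_i\in Z_i$ for all $i$ is $k^{-k}$. Hence, for $g\in G$,
$$\Psi_\chi(g)=\frac{k^k}{k!}\,\mathbb E\,\Theta[g(\chi1_{Z_1}),\dots,g(\chi1_{Z_k})].$$
Lemma 5.4 gives $\|\Psi_\chi(g)\|\le(6k)^k$. Since the domain is $\ell^1(G)$, the same bound holds for $\|\Psi_\chi\|$.

*The approximation.* Let $z=h\prod_i(1-c_i)\in\mathcal Z$ and $M_i=\pi_1(h(1-c_i))$. By Lemma 3.2 and the symmetry of $\theta$,
$$\Psi_\chi(z)=\Theta[M_1\chi,\dots,M_k\chi],$$
where functions act as multiplication operators. In the $i$-th entry we may replace $\chi$ by $\chi1_{\operatorname{supp}c_i}$.

If each $\eta_i$ vanishes outside $\operatorname{supp}c_i$, then $\Theta[M_1\eta_1,\dots,M_k\eta_k]$ is a signed sum of the $2^k$ terms $\Theta[g\eta_1,\dots,g\eta_k]$ with $g=hc_1^{e_1}\cdots c_k^{e_k}$ and $e_i\in\{0,1\}$. By Lemma 5.4, its norm is at most $12^k\prod_i\|\eta_i\|_\infty$. We also have $\|\chi1_{\operatorname{supp}c_i}-\chi^{(i)}\|_\infty\le\delta$. Changing one entry at a time yields
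$$\big\|\Psi_\chi(z)-\Theta[M_1\chi^{(1)},\dots,M_k\chi^{(k)}]\big\|\le k\,12^k\delta .$$
It remains to prove that
$$\Theta[M_1\chi^{(1)},\dots,M_k\chi^{(k)}]=z_\chi . \tag{5.3}$$

Each level is contained in $\operatorname{supp}c_i$ or disjoint from it. Let $L\subseteq\operatorname{supp}c_i$ be a level on which $\chi\ne0$. Since the castle $R$-carries $\chi$, all sets $c_i^eL$ and $hc_i^eL$ are inner levels of the tower containing $L$. Thus, for $V=L\cup c_iL\cup c_i^2L$, the element $(c_i)_V$ is a $3$-cycle in $H$. The distinct sets $V$ obtained in this way partition the support of $\chi^{(i)}$, and $\chi^{(i)}$ is constant on each of them. Consequently,
$$M_i\chi^{(i)}=\sum_V\chi^{(i)}(V)\,\pi_1\big(h(1-(c_i)_V)\big).$$

Expand both sides of (5.3) over the tuples $(V_1,\dots,V_k)$ of such sets. For each tuple, $h$ translates the $3k$ levels involved to distinct inner levels of their respective towers. Hence some $h'\in H$ agrees with $h$ on $\bigcup_iV_i$. Replacing $h$ by $h'$ changes neither the operators $\pi_1(h(1-(c_i)_{V_i}))$ nor, by Lemma 3.3(1), the class of $h\prod_i(1-(c_i)_{V_i})$. Lemma 5.5 now shows that the two expansions agree term by term. ∎

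Polynomial interpolation removes the weights.

**Proposition 5.7.** *There is a constant $C$, depending only on $k$ and $d$, with the following property. For every finite set $\mathcal Z$ of basic elements and every $\varepsilon>0$, there is a linear map $\Psi\colon\ell^1(G)\to\mathcal Q$ such that*
$$\Psi(P_k)=0,\qquad\|\Psi\|\le C,\qquad\|\Psi(z)-(z+J_k)\|<\varepsilon\quad(z\in\mathcal Z).$$

*Proof.* Let $m$ be as in Lemma 5.2. A vector-valued polynomial $Q$ of degree at most $k$ in $m$ variables agrees on $\{0,1\}^m$ with a polynomial of degree at most $k$ having only square-free monomials. Möbius inversion therefore gives
$$Q(1,\dots,1)=\sum_{|S'|\le k}\ \sum_{S\subseteq S'}(-1)^{|S'\setminus S|}\,Q(1_S),$$
where $S'$ runs over subsets of $\{1,\dots,m\}$. If $Q(0)=0$, this takes the form
$$Q(1,\dots,1)=\sum_{1\le|S|\le k}n_S\,Q(1_S),$$
with integers $n_S$ depending only on $m$ and $k$. Put $D=\sum_S|n_S|$ and $C=(6k)^kD$.

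Take $R$ from Lemma 5.6, choose $\delta>0$ with $k12^kD\delta<\varepsilon$, and take $\chi_1,\dots,\chi_m$ from Lemma 5.2. Apply the interpolation formula to $Q(s)=z_{s_1\chi_1+\dots+s_m\chi_m}$. Since $\sum_l\chi_l=1$, we obtain
$$z+J_k=\sum_{1\le|S|\le k}n_S\,z_{\chi_S}\qquad(z\in\mathcal Z).$$
By Lemma 5.6, the map $\Psi=\sum_Sn_S\Psi_{\chi_S}$ has all the required properties. ∎

## 6. Proof of the main results

We first close the gap left by Proposition 4.2.

**Theorem 6.1.** *For every $k\ge0$, we have $J_k=P_k$.*

*Proof.* The case $k=0$ is clear, and $J_k\subseteq P_k$ by Lemma 3.2. Let $k\ge1$, assume that $J_{k-1}=P_{k-1}$, and take $f\in P_k$. Then $f\in J_{k-1}$.

Given $\varepsilon>0$, choose a linear combination $f_0$ of basic elements with $\|f-f_0\|_1<\varepsilon$. Proposition 5.7 provides a map $\Psi$ of norm at most $C$ with $\Psi(f)=0$ and $\|\Psi(f_0)-(f_0+J_k)\|<\varepsilon$. It follows that
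$$\|f+J_k\|\le2\varepsilon+\|\Psi(f_0-f)\|\le(2+C)\varepsilon .$$
Since $C$ does not depend on $\varepsilon$, we conclude that $f\in J_k$. ∎

**Theorem 6.2.** *Let $G$ be the derived subgroup of the topological full group of a free minimal $\mathbb Z^d$-action on the Cantor set. The non-zero proper ideals of $\ell^1(G)$ are exactly $P_0\supsetneq P_1\supsetneq\cdots$. Each of them is the kernel of an irreducible unitary representation, and spectral synthesis holds for $G$.*

*Proof.* By Proposition 4.2 and Theorem 6.1, every non-zero proper ideal is some $P_k$. Lemma 3.2 shows that the sequence is strictly decreasing, so none of its terms is zero. Spectral synthesis follows from Section 2.1.

In particular, $P_k$ is an intersection of kernels of irreducible unitary representations. Every ideal strictly containing $P_k$ contains $J_{k-1}$, which is not contained in $P_k$. So one of these kernels equals $P_k$. ∎

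**Corollary 6.3.** *Let $G$ be the derived subgroup of the topological full group of an infinite minimal $\mathbb Z$-subshift. Then $G$ is an infinite, finitely generated, simple, amenable group for which spectral synthesis holds.*

*Proof.* An infinite minimal subshift is a Cantor set on which $\mathbb Z$ acts freely. The group $G$ is infinite because it contains every finite alternating group. It is simple and finitely generated by [Mat06, Theorems 4.9 and 5.4], and amenable by [JM13]. Theorem 6.2 applies with $d=1$. ∎

We turn to the locally finite example. Hall's universal group [Hal59] is a countable, simple, locally finite group with the following property: the inclusion of any finite subgroup $K$ extends to an embedding of any finite group containing $K$.

**Theorem 6.4.** *Let $G$ be Hall's universal group. The augmentation ideal is the only non-zero proper ideal of $\ell^1(G)$. In particular, spectral synthesis holds for $G$.*

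*Proof.* Let $I\ne0$ be an ideal, and take $f\in I$ with $f(1)=1$. Choose a finite subgroup $K$ such that $f'=f1_{G\setminus K}$ has norm less than one. The regular action on $V=\mathbb F_2^K$ embeds $K$ in $\operatorname{GL}(V)$. We may therefore assume that
$$K\le V\rtimes\operatorname{GL}(V)\le G .$$

The character $v\mapsto(-1)^{v(1)}$ of $V$ has trivial stabiliser in $K$. Its minimal idempotent $p\in\mathbb C[V]$ thus satisfies $pgp=0$ for $g\in K\setminus\{1\}$, and it has norm one. Hence $pfp=p+pf'p$, and $p\in I$ as in (4.1).

The group $\operatorname{GL}(V)$ acts transitively on the non-trivial characters of $V$. So $I$ contains all their idempotents, and therefore contains $1-v$ for every $v\in V$. The normal subgroup $\{g\in G\mid1-g\in I\}$ is then non-trivial, and by simplicity it is all of $G$. Thus $I$ contains the augmentation ideal, which has codimension one. ∎

**Remark 6.5.** Amenability cannot be strengthened to elementary amenability in Theorem A. An infinite, finitely generated, elementary amenable group has an infinite virtually abelian quotient, as one sees by induction along Chou's hierarchy [Cho80]. Spectral synthesis passes to quotient groups, and it fails for infinite virtually abelian groups [FKS99].

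For the same reason, Theorem B concerns the derived subgroup. The full group of a minimal $\mathbb Z$-action maps onto $\mathbb Z$ by the index map, so synthesis fails for it.

**Remark 6.6.** All our examples are infinite simple groups. The arguments do not address groups with finite, or relatively compact, conjugacy classes, for which spectral synthesis is discussed in [FKS99].
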